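\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Galg}{\mathrm{G}_{\mathrm{alg}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}

\title[Hyperk\"ahler varieties with Eisenstein multiplication]{On the Hodge conjecture for hyperk\"ahler varieties with Eisenstein multiplication}
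\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider projective hyperk\"ahler varieties of $\mathrm{K3}^{[m]}$-type whose transcendental lattice has rank at most $18$ and admits multiplication by $\sqrt{-3}$. Their homological motives are abelian. Outside three exceptional endomorphism types, we prove the Hodge and Tate conjectures for arbitrary products of such varieties and of CM abelian varieties. When the endomorphism field is $\Q(\sqrt{-3})$ and $m\le 5$, we also prove the generalized Hodge conjecture. The main step is to construct algebraic cycles for the determinant and the exterior square of the transcendental lattice.
\end{abstract}

\maketitle

\section{Introduction}
\setcounter{subsection}{-1}
\subsection{}
Floccari \cite{Flo} proved the Mumford--Tate conjecture for hyperk\"ahler varieties of $\mathrm{K3}^{[m]}$ and $\mathrm{OG}10$-type. It is now known for all hyperk\"ahler varieties, by work of Tang--Zou \cite{TZ} and Ito--Zou \cite{IZ}. Hodge classes and Tate classes therefore span the same spaces, and the remaining question is whether these classes are algebraic.

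For a variety $X$ of $\mathrm{K3}^{[m]}$-type, this question is governed by the rational transcendental lattice $T(X)\subset H^2(X,\Q)$. Hodge isometries between such lattices are algebraic \cite{Bus,Huy19,Mar}. A product of several varieties carries Hodge classes of a different nature as well. Suppose that two of the lattices have the same CM field of endomorphisms, embedded in $\C$ through its action on the $2$-form. Their determinants over this field are then isomorphic Hodge structures up to a Tate twist, even if the two varieties are otherwise unrelated. The resulting classes are analogous to Weil classes on abelian varieties. We prove that they are algebraic for a class of varieties defined by a Hodge-theoretic condition alone.

\subsection{Results}
Let $E(X)$ be the field of Hodge endomorphisms of $T(X)$. We say that $X$ has \emph{Eisenstein multiplication} if $E(X)$ contains a square root of $-3$. We do not assume that this endomorphism comes from an automorphism of $X$. We call such an $X$ \emph{exceptional} if
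\[
\bigl(\dim_{E(X)}T(X),\ [E(X):\Q]\bigr)\in\{(3,4),\ (4,4),\ (3,6)\}.
\]
For each $m\geq 1$, the varieties with Eisenstein multiplication and $\dim_\Q T(X)\le 18$ form countably many families of dimension up to $8$. The exceptional ones lie in families of dimension at most $3$.

\begin{theo}\label{main}
Let $X_1,\dots,X_s$ be complex hyperk\"ahler varieties, with $X_i$ of $\mathrm{K3}^{[m_i]}$-type. Assume that each $X_i$ has Eisenstein multiplication, satisfies $\dim_\Q T(X_i)\le 18$, and is not exceptional. Let $B$ be an abelian variety of CM type. Then the Hodge conjecture holds for
\[
X_1\times\dots\times X_s\times B .
\]
If the factors are defined over a finitely generated subfield of $\C$, the Tate conjecture holds for this product too.
\end{theo}

The factors may be repeated. In general the proof uses the Hodge conjecture for CM abelian varieties, from the recent preprint \cite{OAI}. This input is not needed when $E(X_i)=\Q(\sqrt{-3})$ for all $i$ and $B$ is a power of the elliptic curve with $j$-invariant $0$.

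\begin{theo}\label{ghc}
Let $X$ be of $\mathrm{K3}^{[m]}$-type with $m\le 5$. Assume that $E(X)=\Q(\sqrt{-3})$ and $\dim_\Q T(X)\le 18$. Then the generalized Hodge conjecture holds for $X$.
\end{theo}

Both results start from the following statement, in which exceptional varieties are allowed.

\begin{theo}\label{abelian}
Let $X$ be of $\mathrm{K3}^{[m]}$-type, with Eisenstein multiplication.
\begin{enumerate}
\item[(a)] If $\dim_\Q T(X)\le 18$, the homological motive of $X$ is abelian.
\item[(b)] If $X$ is a $\mathrm{K3}$ surface, of any Picard number, its Chow motive is of abelian type. In particular, it is finite-dimensional in the sense of Kimura and O'Sullivan.
\end{enumerate}
\end{theo}

These results fall short of the Hodge conjecture for all products of varieties of $\mathrm{K3}^{[m]}$-type. They say nothing about totally real endomorphism fields, and we do not prove that the full Kuga--Satake correspondence is algebraic.

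\subsection{Overview of the contents}
In \S\ref{s:motives} we express the Hodge conjecture as an equality of two algebraic groups. In \S\ref{s:eis} we attach to $X$ an abelian variety $A(X)$, and we show that $T(X)$ occurs in every sufficiently large family with Eisenstein multiplication. In \S\ref{s:model} we apply this to a family of K3 surfaces dominated by products of curves, and we obtain Theorem \ref{abelian}.

In \S\ref{s:criterion} we reduce the Hodge conjecture for products to one condition on each factor: the determinant of $\h^1(A(X))$ over $E(X)$ should be a CM motive. We verify this condition in \S\ref{s:proof} by two constructions, one using a Fermat hypersurface and one using a uniruled threefold. The second construction also gives Theorem \ref{ghc}, in \S\ref{s:ghc}.

\subsection{Related works}
For powers of a single K3 surface with CM endomorphism field, the Hodge conjecture follows from \cite{RM} and \cite{Bus}; no determinant classes occur there. For varieties of generalized Kummer type and their powers, it is proved in \cite{FF} and \cite{WW}. Proofs of the Kuga--Satake conjecture and of the Hodge conjecture for products of K3 surfaces were announced by OpenAI in October 2026 and then withdrawn; see \cite{LS}. We make no use of them.

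The closest predecessors of Theorem \ref{abelian} are the results of Bolognesi--Laterveer \cite{BL} on two families of K3 surfaces with an automorphism of order $3$, and of van Geemen--Izadi \cite{vGI} and Laterveer \cite{Lat} on cyclic cubic fourfolds. That theorem is obtained by transporting such examples along isogenies. The abelian variety $A(X)$ is van Geemen's half twist \cite{vG}. The use of symmetric products of a cyclic cover to study its determinant is an idea found in the work of Schoen \cite{Sch} and Terasoma \cite{Ter}.

\subsection{Notation and conventions}
Varieties are complex and projective unless stated otherwise, and cohomology has rational coefficients. A variety of $\mathrm{K3}^{[1]}$-type is a K3 surface. We put $\zeta=e^{2\pi i/6}$ and $K=\Q(\zeta)\subset\C$. If $V$ is a $K$-vector space, we write $V\otimes_\Q\C=V_+\oplus V_-$, where $K$ acts on $V_+$ through the inclusion $K\subset \C$. The \emph{level} of a Hodge structure is the largest $|p-q|$ with $h^{p,q}\neq0$.

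\section{Homological motives}\label{s:motives}
\setcounter{subsection}{-1}
\subsection{}
Let $\mathrm{Mot}$ be the category of homological motives generated by the smooth varieties which satisfy the Lefschetz standard conjecture. These include curves, surfaces, abelian varieties and hypersurfaces \cite{Kle}, as well as varieties of $\mathrm{K3}^{[m]}$-type \cite{CM}. After the usual change of signs, $\mathrm{Mot}$ is a semisimple tannakian category, with Betti cohomology as a fibre functor \cite{Jan}. In particular, a submotive of a given motive is determined by its realization.

We write $\h(X)$ for the motive of $X$, and $\langle\cM\rangle$ for the tannakian subcategory generated by $\cM$ and $\Q(1)$. A motive is \emph{abelian} (resp.\ \emph{CM}) if it lies in $\langle \h^1(A)\rangle$ for some abelian variety $A$ (resp.\ some abelian variety $A$ of CM type). The latter condition asserts the existence of algebraic cycles; it is not only a condition on the Hodge structure. Every morphism of Hodge structures $H^1(A)\to H^1(A')$ is algebraic.

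If a number field $E$ acts on motives $\cM$ and $\mathcal N$, then $\cM\otimes_E\mathcal N$ and $\bigwedge^j_E\cM$ are defined as direct summands of $\cM\otimes\mathcal N$ and $\cM^{\otimes j}$.

\subsection{}\label{groups}
Let $\Galg(\cM)$ be the tannakian group of $\langle\cM\rangle$, and let $\MT(\cM)$ be the Mumford--Tate group of the realization of $\cM\oplus\Q(1)$. Both groups are reductive, and $\MT(\cM)\subset\Galg(\cM)$. They are equal if and only if all Hodge classes on all objects of $\langle\cM\rangle$ are algebraic. In this language the main theorem of \cite{OAI} reads as follows.

\begin{theo}[\cite{OAI}]\label{cm}
If $\cM$ is a CM motive, then $\MT(\cM)=\Galg(\cM)$.
\end{theo}

Let $J$ be the elliptic curve $y_0^2=x_0^3+1$, and put $\cE=\h^1(J)$. We let $K$ act on $\cE$ so that $H^1(J)_+=H^{1,0}(J)$. For $\cM\in\langle\cE\rangle$, Theorem \ref{cm} is classical, since the Hodge ring of a power of an elliptic curve is generated by divisors.

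\section{Eisenstein multiplication}\label{s:eis}
\setcounter{subsection}{-1}
\subsection{}\label{zarhin}
Let $X$ be a hyperk\"ahler variety with Eisenstein multiplication. Write $T=T(X)$ and $E=E(X)$, and let $q$ be the Beauville--Bogomolov form. The action of $E$ on $H^{2,0}(X)$ defines an embedding $\tau_X\colon E\to\C$. We use it to regard $K$ as a subfield of $E$, so that $H^{2,0}(X)\subset T_+$. Put $r=\dim_KT$ and $n=\dim_ET$.

By Zarhin \cite{Zar}, $T$ is an irreducible Hodge structure, $E$ is a CM field, and adjunction with respect to $q$ induces complex conjugation on $E$. Moreover, the Hodge group of $T$ is the group of all $E$-linear isometries of $(T,q)$. We denote its derived group by $\SU(X)$. It consists of the elements of determinant $1$ over $E$, it is connected, and its Lie algebra is simple over $\Q$ if $n\ge2$.

Decompose $T_\C=\bigoplus_{\tau\colon E\to\C}T_\tau$. The summand $T_{\tau_X}$ has $h^{2,0}=1$ and $h^{1,1}=n-1$. The summands other than $T_{\tau_X}$ and its conjugate are of type $(1,1)$. We have
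\begin{equation}\label{eq:lie}
\mathrm{Lie}\,\SU(X)_\C=\bigoplus_{\tau|_K=\mathrm{id}}\mathfrak{sl}(T_\tau).
\end{equation}

\subsection{The half twist}
The polarizable Hodge structure $W=\Hom_K(H^1(J),T)$ has weight $1$, and $W_+$ has $h^{1,0}=1$ and $h^{0,1}=r-1$. Hence $W=H^1(A(X))$ for an abelian variety $A(X)$, unique up to isogeny, on which $E$ acts. By construction $T\cong W\otimes_KH^1(J)$. We put
\[
\cW(X)=\h^1(A(X)),\qquad \cD(X)=\textstyle\bigwedge^n_E\cW(X).
\]

\subsection{}
There is a unique $K$-Hermitian form on $T$ whose trace is $q$. Its signature is $(1,r-1)$. Let now $V$ be any $K$-Hermitian space of signature $(1,r'-1)$, and let $\mathbb B(V)$ be the complex ball of positive lines in $V_+$. A point $b\in\mathbb B(V)$ defines a Hodge structure of K3 type on $V$, with $V^{2,0}=b$. Its transcendental part $T_b$ is the smallest $\Q$-subspace of $V$ whose complexification contains $b$.

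\begin{lemm}\label{density}
Assume that $r'>r$, and let $\Omega\subset\mathbb B(V)$ be a nonempty open subset. Then $T$ is Hodge isometric to $T_b$ for some $b\in\Omega$.
\end{lemm}

\begin{proof}
By Landherr's theorem \cite{Lan}, Hermitian spaces over $K$ are classified by their dimension, their signature, and their determinant in $\Q^\times/N_{K/\Q}(K^\times)$. For a suitable positive rational number $c$, the spaces $T\perp\langle-1,\dots,-1,-c\rangle$ and $V$ have the same invariants. So there is a $K$-linear isometric embedding $\iota\colon T\to V$.

The unitary group $\mathrm U(V)(\mathbb R)$ acts transitively on $\mathbb B(V)$, and $\mathrm U(V)(\Q)$ is dense in it by real approximation. After composing $\iota$ with an element of $\mathrm U(V)(\Q)$, we may thus assume that $b=\iota(H^{2,0}(X))$ lies in $\Omega$. Then $T_b=\iota(T)$.
\end{proof}

\section{An abelian model for the motive}\label{s:model}
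\setcounter{subsection}{-1}
\subsection{}\label{family}
Let $f\in\C[t]$ be monic of degree $12$ with distinct roots. Consider the elliptic K3 surface and the smooth projective curve
\[
S_f\colon\ y^2=x^3+f(t),\qquad\qquad C_f\colon\ z^6=f(t).
\]
The group $\mu_6$ acts on $C_f$ by $z\mapsto az$, and on $J$ by $(x_0,y_0)\mapsto(a^{-2}x_0,a^{-3}y_0)$. Setting $x=z^2x_0$ and $y=z^3y_0$ identifies $S_f$ birationally with $(C_f\times J)/\mu_6$. The $2$-form $dt\wedge dx/y$ pulls back to $(dt/z)\wedge(dx_0/y_0)$. The element $a\in\mu_6$ multiplies $dt/z$ by $a^{-1}$ and $dx_0/y_0$ by $a$.

Let $\cV_f\subset\h^1(C_f)$ be the summand on which $\mu_6$ acts through its two faithful characters, and let $V_f$ be its realization. We let $K$ act on it so that $dt/z\in (V_f)_+$. The forms $t^i\,dt/z^e$, with $1\le e\le 5$ and $0\le i\le 2e-2$, are a basis of $H^{1,0}(C_f)$. Hence $(V_f)_+$ has $h^{1,0}=1$ and $h^{0,1}=9$.

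\begin{lemm}\label{realize}
Let $X$ have Eisenstein multiplication and $\dim_\Q T(X)\le18$. Then $T(X)$ is Hodge isometric to $T(S_f)$ for some $f$.
\end{lemm}

\begin{proof}
We recall the periods of this family, see also \cite{AS}. The automorphism $x\mapsto\zeta^2x$ of $S_f$ has order $3$ and multiplies the $2$-form by $\zeta^2$. Its fixed locus is the disjoint union of the zero section and the genus $5$ curve $y^2=f(t)$. By the Lefschetz formula its trace on $H^2(S_f)$ is $-8$, so its invariant subspace has dimension $2$. This subspace contains an ample class. Its orthogonal complement is therefore a $K$-Hermitian space $V$ of signature $(1,9)$, and the period of $S_f$ lies in the $9$-dimensional ball $\mathbb B(V)$.

The singular fibres of $S_f$ lie over the roots of $f$, and twelve points of $\PP^1$ have $9$ moduli. A K3 surface has at most countably many elliptic fibrations. By the Torelli theorem, the local period map on this $9$-dimensional moduli space has countable fibres. It is therefore open, and Lemma \ref{density} applies.
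\end{proof}

\subsection{}
We need the following results on isogenies.

\begin{theo}\label{isogeny}
Let $X$ and $X'$ be of $\mathrm{K3}^{[m]}$-type, and assume that $H^2(X)$ and $H^2(X')$ are Hodge isometric.
\begin{enumerate}
\item[(a)] \emph{(Huybrechts \cite[Theorem 0.2]{Huy19})} If $m=1$, the Chow motives of $X$ and $X'$ are isomorphic.
\item[(b)] \emph{(Markman \cite[Theorem 1.1]{Mar})} If $m\ge2$, there is an algebraic correspondence which induces an isomorphism $H^*(X)\cong H^*(X')$.
\end{enumerate}
\end{theo}

By Witt's theorem, the hypothesis holds as soon as $T(X)$ and $T(X')$ are Hodge isometric.

\begin{prop}\label{model}
Let $X$ be of $\mathrm{K3}^{[m]}$-type, with Eisenstein multiplication and $\dim_\Q T(X)\le18$. There exists $f$ with the following properties.
\begin{enumerate}
\item[(a)] $\h(X)$ is a direct summand of a sum of Tate twists of $\h(S_f^{[m]})$.
\item[(b)] There is a $K$-linear decomposition $\cV_f\cong\cW(X)\oplus\cW'$ with $\cW'\in\langle\cE\rangle$.
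\item[(c)] $\h(X)\in\langle\cW(X)\oplus\cE\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $f$ as in Lemma \ref{realize}. We have $T(S_f^{[m]})=T(S_f)$, so (a) follows from Theorem \ref{isogeny} and the semisimplicity of $\mathrm{Mot}$.

Let $\mathfrak t\subset\h^2(S_f)$ be the submotive with realization $T(S_f)$. The rational map $C_f\times J\dashrightarrow S_f$ gives a morphism $\mathfrak t\to\h^2(C_f\times J)$. It is nonzero, hence injective. The image $T'$ of $T(S_f)$ is the smallest $\Q$-subspace whose complexification contains $(dt/z)\wedge(dx_0/y_0)$. This class lies in $(V_f\otimes_KH^1(J))_+$. Thus $T'$ is a $K$-subspace of $V_f\otimes_KH^1(J)$, and its $K$-structure is the one fixed in \S\ref{zarhin}.

Applying $\Hom_K(H^1(J),-)$, we obtain a $K$-linear embedding of Hodge structures $H^1(A(X))\to V_f$. It is algebraic, so $\cV_f\cong\cW(X)\oplus\cW'$. The realization $W'$ of $\cW'$ has $W'_+$ purely of type $(0,1)$. Hence $W'$ is a sum of copies of $H^1(J)$, with the conjugate action of $K$. This proves (b).

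The submotives $\mathfrak t$ and $\cW(X)\otimes_K\cE$ of $\h^2(C_f\times J)$ have the same realization, so they are equal. Therefore $\h(S_f)\in\langle\cW(X)\oplus\cE\rangle$. By de Cataldo--Migliorini \cite{dCM}, $\h(S_f^{[m]})$ is a sum of Tate twists of the motives
\begin{equation}\label{eq:hilb}
\bigotimes_{i\ge1}\Sym^{a_i}\h(S_f),\qquad \sum_i i\,a_i=m.
\end{equation}
Together with (a), this gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{abelian}}
Part (a) is Proposition \ref{model}(c). Let $X$ be a K3 surface. If $\dim_\Q T(X)\le18$, its Chow motive is that of some $S_f$, by Lemma \ref{realize} and Theorem \ref{isogeny}(a). This motive is of abelian type, because $S_f$ is dominated by a product of curves.

The remaining case is $\dim_\Q T(X)=20$. Consider the smooth cubic fourfolds $Y$ of the form $x_5^3=g(x_0,\dots,x_4)$. After a Tate twist and a change of sign, their primitive cohomology is a $K$-Hermitian space of signature $(1,10)$, and the period map has open image in the corresponding ball \cite{ACT}. By Lemma \ref{density}, we can choose $Y$ so that its transcendental cohomology, normalized in this way, is Hodge isometric to $T(X)$.

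This Hodge structure is also the transcendental part of the Mukai lattice of the Kuznetsov component of $Y$. By Witt cancellation, the algebraic part of that lattice is rationally isometric to the sum of $\mathrm{NS}(X)$ and a hyperbolic plane. It thus contains a nonzero isotropic vector. By \cite{Huy17} and \cite[Proposition 33.1]{BLMNPS}, the Kuznetsov component is then equivalent to the derived category of a twisted K3 surface $(S,\alpha)$, and $T(S)$ is Hodge isometric to $T(X)$.

By \cite[Theorem 0.4]{Bul}, the transcendental Chow motives of $S$ and $Y$ agree up to a Tate twist. The Chow motive of $Y$ is of abelian type \cite{Lat}. So the same holds for $S$, and for $X$ by Theorem \ref{isogeny}(a). \qed

\begin{coro}
Let $X_1,\dots,X_s$ be varieties over a number field $k\subset\C$, each satisfying the hypotheses of one part of Theorem \ref{abelian}. For all but finitely many places $v$ of $k$, the Tate conjecture holds for the product of the reductions of the $X_i$ with any abelian variety over the residue field.
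\end{coro}

\begin{proof}
The motive of $\prod X_i$ is a summand of a sum of Tate twists of the motive of an abelian variety. By spreading out and specializing, we may define this abelian variety and the cycles involved over a finite extension of $k$. They then specialize at almost all places. This reduces the assertion to abelian varieties over finite fields, for which it follows from Theorem \ref{cm} by Milne's theorem \cite{Mil}.
\end{proof}

\section{A sufficient condition}\label{s:criterion}
\setcounter{subsection}{-1}
\subsection{}
Let $X_1,\dots,X_s$ be as in Proposition \ref{model}, and let $B$ be an abelian variety of CM type. We write $T_i$, $E_i$, $\tau_i$ and $n_i$ for the data of \S\ref{zarhin} attached to $X_i$, and we put
\[
\cM=\cW(X_1)\oplus\dots\oplus\cW(X_s)\oplus\cE\oplus\h^1(B).
\]
By Proposition \ref{model}(c), the motive of $X_1\times\dots\times X_s\times B$ lies in $\langle\cM\rangle$.

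\begin{prop}\label{criterion}
If $\cD(X_i)$ is a CM motive for all $i$, then $\MT(\cM)=\Galg(\cM)$.
\end{prop}

If $n_i=1$, then $A(X_i)$ is of CM type, and we absorb it into $B$. If $T_i\cong T_j$ as Hodge structures, then $\cW(X_i)\cong\cW(X_j)$, and we drop one of the two. These changes do not affect $\langle\cM\rangle$. We may therefore assume that all $n_i\ge2$ and that the $T_i$ are pairwise non-isomorphic.

We let $\SU(X_i)$ act on $H^1(A(X_i))=\Hom_K(H^1(J),T_i)$ through $T_i$, and trivially on the other summands of $\cM$.

\begin{lemm}\label{goursat}
The derived group of $\MT(\cM)$ is $\prod_i\SU(X_i)$.
\end{lemm}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the derived group. It acts trivially on $H^1(J)$ and $H^1(B)$. By \S\ref{zarhin}, it is a subalgebra of $\bigoplus_i\mathrm{Lie}\,\SU(X_i)$ which surjects onto each summand. The summands are simple, so it is enough to show that $\mathfrak g$ surjects onto each pair of them.

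Suppose that this fails for $i\ne j$. By Goursat's lemma, the image of $\mathfrak g$ is the graph of an isomorphism $\mathrm{Lie}\,\SU(X_i)\cong\mathrm{Lie}\,\SU(X_j)$. It is an isomorphism of Hodge structures, since $\MT(\cM)$ normalizes $\mathfrak g$. In \eqref{eq:lie}, exactly one summand is not purely of type $(0,0)$. The isomorphism therefore matches $\mathfrak{sl}(T_{i,\tau_i})$ with $\mathfrak{sl}(T_{j,\tau_j})$. In particular $n_i=n_j=n$, and the $\mathfrak g_\C$-module $T_{j,\tau_j}$ is isomorphic to $T_{i,\tau_i}$ or to its dual.

By Schur's lemma, such an isomorphism respects the Hodge gradings up to a shift. In decreasing order of $p$, the Hodge numbers of $T_{i,\tau_i}$ and $T_{j,\tau_j}$ are $(1,n-1)$, whereas those of their duals are $(n-1,1)$. This excludes the dual when $n\ge3$. When $n=2$, the module is self-dual. In all cases $T_{i,\tau_i}\cong T_{j,\tau_j}$, and the isomorphism preserves Hodge types.

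Let $N$ be the space of $K$-linear $\mathfrak g$-equivariant maps $T_i\to T_j$. It is a rational Hodge structure of weight $0$, and we have just seen that $N\neq0$. The space $N_\C$ is spanned by isomorphisms $T_{i,\tau}\to T_{j,\tau'}$, where $\tau$ and $\tau'$ agree on $K$. For such an isomorphism, either $(\tau,\tau')$ is $(\tau_i,\tau_j)$ or its conjugate, or both spaces are of type $(1,1)$. Hence $N$ is purely of type $(0,0)$. A nonzero element of $N$ is then an isomorphism of Hodge structures $T_i\cong T_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
The motive $\cM_0=\bigoplus_i\cD(X_i)\oplus\cE\oplus\h^1(B)$ is CM and lies in $\langle\cM\rangle$. Consider the surjection
\[
\pi\colon\Galg(\cM)\longrightarrow\Galg(\cM_0).
\]
It maps $\MT(\cM)$ onto $\MT(\cM_0)$, which equals $\Galg(\cM_0)$ by Theorem \ref{cm}. It remains to show that $\ker\pi\subset\MT(\cM)$.

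An element of $\ker\pi$ acts trivially on $\Q(1)$, $H^1(J)$ and $H^1(B)$. Its action on $T_i=H^1(A(X_i))\otimes_KH^1(J)$ is $E_i$-linear, because $E_i$ acts on $A(X_i)$ up to isogeny. This action has determinant $1$ over $E_i$, because it is trivial on $\cD(X_i)$. It also preserves $q$: the proof of Proposition \ref{model} identifies $\cW(X_i)\otimes_K\cE$ with the transcendental motive of a surface, and $q$ with the intersection form, which is algebraic. Thus $\ker\pi\subset\prod_i\SU(X_i)$, and we conclude by Lemma \ref{goursat}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}
\setcounter{subsection}{-1}
\subsection{}\label{sym}
Let $X$ and $f$ be as in Proposition \ref{model}, and write $C=C_f$ and $\cV=\cV_f$. We first describe the exterior powers of $\cV$ geometrically. For $j\geq 1$, the group
\[
\Gamma_j=\ker\bigl(\mu_6^{\,j}\xrightarrow{\ \mathrm{product}\ }\mu_6\bigr)\rtimes\mathfrak S_j
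\]
acts on $C^j$. The quotient $Z_j=C^j/\Gamma_j$ is normal, and finite of degree $6$ over $\Sym^j\PP^1=\PP^j$.

We view $\PP^j$ as the projective space of polynomials $P$ of degree at most $j$. Each of the twelve roots $\alpha$ of $f$ defines a linear form $\ell_\alpha(P)=P(\alpha)$. For $j\le 10$, any $j+1$ of these forms are linearly independent, by Vandermonde's determinant. On the affine chart of monic polynomials $P=\prod_i(t-t_i)$, the invariant function $w=z_1\cdots z_j$ satisfies
\begin{equation}\label{eq:cover}
w^6=\prod_if(t_i)=\prod_\alpha\ell_\alpha(P).
\end{equation}
Hence $w$ generates the function field of $Z_j$ over that of $\PP^j$.

The subgroup $\Gamma_j\cap\mu_6^{\,j}$ acts trivially on $\cV\otimes_K\dots\otimes_K\cV\subset\h^j(C^j)$. Since $\cV$ sits in odd degree, the $\mathfrak S_j$-invariants of this motive are the alternating tensors. Therefore
\begin{equation}\label{eq:wedge}
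\textstyle\bigwedge^j_K\cV\subset\h(C^j)^{\Gamma_j}.
\end{equation}

\subsection{The determinant}

\begin{prop}\label{det}
The motive $\bigwedge^r_K\cW(X)$, where $r=\dim_KT(X)$, lies in $\langle\cE\rangle$.
\end{prop}

\begin{proof}
Take $j=10$. The twelve forms $\ell_\alpha$ satisfy a single linear relation $\sum c_\alpha\ell_\alpha=0$, with all $c_\alpha\ne0$. Let $\Phi\subset\PP^{11}$ be the Fermat hypersurface $\sum x_\alpha^6=0$. The equations $c_\alpha\ell_\alpha=x_\alpha^6$ define a finite Galois cover $\Phi\to\PP^{10}$.

Let $\ell_\infty(P)$ be the coefficient of $t^{10}$ in $P$; it pulls back to a form of degree $6$ on $\Phi$. A constant multiple of the rational function $\ell_\infty^{-2}\prod x_\alpha$ satisfies \eqref{eq:cover}. So the function field of $\Phi$ contains that of $Z_{10}$. By normality, $Z_{10}=\Phi/\Gamma$ for a subgroup $\Gamma$ of the Galois group. The correspondence $\Phi\times_{Z_{10}}C^{10}$ then gives an isomorphism $\h(\Phi)^\Gamma\cong\h(C^{10})^{\Gamma_{10}}$. By \eqref{eq:wedge}, $\bigwedge^{10}_K\cV$ is a summand of $\h(\Phi)$.

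By the inductive structure of Fermat varieties \cite{SK}, $\h(\Phi)$ lies in the category generated by the Fermat sextic curve. The first cohomology of that curve is a sum of distinct characters of $\mu_6^2$, all of order $3$ or $6$. Its Jacobian is thus isogenous to a power of $J$. We conclude that $\bigwedge^{10}_K\cV\in\langle\cE\rangle$.

Finally, Proposition \ref{model}(b) gives
\[
\textstyle\bigwedge^{10}_K\cV\cong\bigwedge^r_K\cW(X)\otimes_K\bigwedge^{10-r}_K\cW' .
\]
The last factor lies in $\langle\cE\rangle$ and has rank one over $K$, so it can be cancelled.
\end{proof}

\subsection{The exterior square}

\begin{prop}\label{square}
There is an abelian variety $A_2$ such that
\[
\textstyle\bigwedge^2_K\cW(X)\otimes_K\cE\cong\h^1(A_2)(-1).
\]
\end{prop}

\begin{proof}
Let $G=\mu_6^2\rtimes\mathfrak S_2$ act on $C\times C\times J$, where $(a,b)\in\mu_6^2$ acts on $J$ through $ab$ and $\mathfrak S_2$ acts trivially on $J$. The element $(a,b)$ acts on $\bigwedge^2(V_f)_+$ by $(ab)^{-1}$ and on $H^1(J)_+$ by $ab$. Hence
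\[
\textstyle\bigwedge^2_K\cV\otimes_K\cE\subset\h^3(C\times C\times J)^G .
\]

We claim that $Y=(C\times C\times J)/G$ is uniruled. We have $Y=(Z_2\times J)/\mu_6$. Setting $x=w^2x_0$ and $y=w^3y_0$, we see from \eqref{eq:cover} that $Y$ is birational to the hypersurface
\[
Y'\colon\quad y^2=x^3+\prod_\alpha\ell_\alpha(u_0,u_1,u_2)
\]
of degree $12$ in $\PP(1,1,1,4,6)$. The twelve lines $\ell_\alpha=0$ are in general position. So $Y'$ is smooth outside finitely many points: those with $x=y=0$ above the intersection points of the lines, and the single point with $u=0$. On the complement, adjunction gives $\omega_{Y'}=\mathcal O(12-13)=\mathcal O(-1)$. General complete intersection curves avoid these points, cover a dense subset of $Y'$, and have negative canonical degree. The claim follows from the criterion of Miyaoka--Mori \cite{MM}.

Let $\nu\colon\widetilde Y\to Y$ be a resolution. As $\widetilde Y$ is uniruled, its group of zero-cycles is supported on a surface. By Bloch--Srinivas \cite{BS}, the identity of $H^3(\widetilde Y)$ is then a sum of two algebraic correspondences. One factors through $H^1(\Sigma_1)(-1)$ and the other through $H^3(\Sigma_2)$, for smooth, possibly disconnected surfaces $\Sigma_1$ and $\Sigma_2$. An ample class gives an algebraic isomorphism $H^1(\Sigma_2)(-1)\to H^3(\Sigma_2)$. Passing to Albanese varieties, we find an abelian variety $A'$ and an algebraic surjection $H^1(A')(-1)\to H^3(\widetilde Y)$.

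Resolve the rational map $C\times C\times J\dashrightarrow\widetilde Y$ by a birational morphism $b$ to $C\times C\times J$ and a morphism $g$ to $\widetilde Y$, both from the same smooth threefold. For $\beta\in H^3(Y)$, the class $b_*g^*\nu^*\beta$ is the pull-back of $\beta$ to $C\times C\times J$. So the image of $b_*g^*$ contains all $G$-invariant classes of degree $3$.

By composition we obtain a morphism $\h^1(A')(-1)\to\h^3(C\times C\times J)$ whose image contains $\bigwedge^2_K\cV\otimes_K\cE$. It therefore contains $\bigwedge^2_K\cW(X)\otimes_K\cE$. By semisimplicity, this last motive is a summand of $\h^1(A')(-1)$, and every such summand has the required form.
\end{proof}

\subsection{}
We can now prove Theorem \ref{main}. Let $X$ be one of the factors, and use the notation of \S\ref{zarhin}. We show that $\cD(X)$ is a CM motive. We have $n\,[E:K]=r\le9$. The solutions with $n\ge3$ and $E\neq K$ are exactly the exceptional types, so three cases remain.

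If $E=K$, then $\cD(X)\in\langle\cE\rangle$ by Proposition \ref{det}. If $n=1$, then $\cD(X)=\h^1(A(X))$ and $A(X)$ is of CM type.

If $n=2$, then $\cD(X)=\bigwedge^2_E\cW(X)$ is a $K$-linear summand of $\bigwedge^2_K\cW(X)$. By Proposition \ref{square}, $\cD(X)\otimes_K\cE\cong\h^1(A'')(-1)$ for an abelian variety $A''$. The field $E$ acts on the Hodge structure $H^1(A'')$, which has dimension one over $E$. Hence $A''$ is of CM type, and $\cD(X)\in\langle\h^1(A'')\oplus\cE\rangle$ is a CM motive.

The Hodge conjecture for the product now follows from Proposition \ref{criterion} and \S\ref{groups}. If all $E_i=K$ and $B$ is a power of $J$, the motive $\cM_0$ in the proof of that proposition lies in $\langle\cE\rangle$, so only the classical case of Theorem \ref{cm} is used.

Assume finally that the factors are defined over a finitely generated field. Their Andr\'e motives are abelian by Theorem \ref{abelian}(a). Each of them satisfies the Mumford--Tate conjecture, by \cite{And}, \cite{Flo} and \cite{Poh}. By Commelin \cite[Theorem 10.3]{Com}, the abelian motives satisfying this conjecture form a tannakian subcategory. So the product satisfies it too, and for the product the Tate conjecture follows from the Hodge conjecture. \qed

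\begin{rema}
By Proposition \ref{criterion}, the exceptional types could be included if one knew that their motives $\cD(X)$ are CM. This would follow from the analogue of Proposition \ref{square} for the third and fourth exterior powers. We have not been able to prove it.
\end{rema}

\section{Proof of Theorem \ref{ghc}}\label{s:ghc}
\setcounter{subsection}{-1}
\subsection{}
Let $X$ be as in Theorem \ref{ghc}, and put $\cM=\cW(X)\oplus\cE$. The category $\langle\cM\rangle$ contains the motives of $X$, $A(X)$, $J$ and $A_2$. By Propositions \ref{criterion} and \ref{det}, all Hodge classes on its objects are algebraic; this does not depend on \cite{OAI}.

Let $H$ be the Hodge group of $\cM$. It acts trivially on $\Q(1)$. Put $U=T(X)_+$ and $\varepsilon=H^{1,0}(J)$. Then $T(X)_\C=U\oplus U^\vee$ and $H^1(J)_\C=\varepsilon\oplus\varepsilon^{-1}$ as $H_\C$-modules, and $H_\C\to\GL(U)$ is surjective by \S\ref{zarhin}. By the definition of $A(X)$ and by Proposition \ref{square}, there are embeddings of $H_\C$-modules
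\begin{equation}\label{eq:emb}
U\subset H^1(A(X))_\C\otimes\varepsilon,\qquad \textstyle\bigwedge^2U\subset H^1(A_2)_\C\otimes\varepsilon .
\end{equation}
Dually, the same holds for $U^\vee$ and $\bigwedge^2U^\vee$, with $\varepsilon^{-1}$ in place of $\varepsilon$.

\subsection{}
Let $N\subset H^k(X)$ be an irreducible sub-Hodge structure of level $l$. We must show that $N$ is supported on a closed subset of codimension at least $(k-l)/2$. Choose an irreducible $H_\C$-submodule $R\subset N_\C$.

Since $m<1+2+3$, at most two of the exponents $a_i$ in \eqref{eq:hilb} are nonzero. By Proposition \ref{model}(a), the module $R$ therefore occurs in
\[
\Sym^aU\otimes\Sym^bU\otimes\Sym^{a'}U^\vee\otimes\Sym^{b'}U^\vee
\]
for some $a,b,a',b'\ge0$. By Pieri's rule, its highest weight $(\lambda_1\ge\dots\ge\lambda_r)$ has at most two positive entries and at most two negative entries. Put $d_+=\max(\lambda_1,0)$ and $d_-=\max(-\lambda_r,0)$. Then $R$ occurs in a tensor product of $d_+$ factors equal to $U$ or $\bigwedge^2U$ and $d_-$ factors equal to $U^\vee$ or $\bigwedge^2U^\vee$.

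By \eqref{eq:emb}, $R$ occurs in a tensor product of $\varepsilon^{d_+-d_-}$ with $d_++d_-$ factors equal to $H^1(A(X))_\C$ or $H^1(A_2)_\C$. Hence it occurs in $H^{l'}(A')_\C$, where $A'$ is a product of copies of $A(X)$, $A_2$ and $J$, and
\[
l'=d_++d_-+|d_+-d_-|=2\max(d_+,d_-).
\]
On the other hand, $p-q$ takes the values $(2,0,\dots,0)$ on $U$. It therefore takes the values $2\lambda_1$ and $2\lambda_r$ on $R$. This shows that $l'\le l$.

\subsection{}
Put $c=(k-l')/2$. We have shown that $\Hom_H(H^{l'}(A'),N)\ne0$. So there is a surjective morphism of Hodge structures $H^{l'}(A')(-c)\to N$, and it is induced by an algebraic cycle on $A'\times X$. This cycle has dimension $\dim X-c$. Its image in $X$ is a closed subset of codimension at least $c\ge(k-l)/2$ which supports $N$. \qed

\end{document}
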